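\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\pD}{{}^pD}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Special divisors over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Brill--Noether existence theorem for arbitrary curves over a fixed finite field. For each $r$ there is a constant $c_r>0$ such that, if $q$ is large in terms of $r$ alone, every curve of genus $g$ over $\Fq$ has an $\Fq$-rational line bundle of degree $d$ with $r+1$ independent sections whenever $g-d+r\leq c_rg$. The corresponding range over an algebraically closed field is $g-d+r\leq g/(r+1)$. The theorem follows from an existence result for rational secant planes of linear systems. This is in turn deduced from a vanishing theorem for the intersection cohomology of the variety of ordered roots of a linear system, which makes no assumption on the singularities of that variety.
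\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The existence theorem for special divisors is one of the basic facts about algebraic curves. Let $C$ be a curve of genus $g$, always assumed smooth, projective and geometrically connected, and let $W^r_d\subset \mathrm{Pic}^d_C$ be the locus of line bundles with at least $r+1$ independent sections. By Riemann--Roch this is all of $\mathrm{Pic}^d_C$ when $g-d+r\leq 0$. Kempf \cite{Kempf} and Kleiman--Laksov \cite{KleimanLaksov} proved that it stays nonempty in the much larger range
\[
g-d+r\leq \frac{g}{r+1}.
\]
This range is optimal for a general curve. We refer to \cite{ACGH} for an account of the theory.

The proofs compute a cohomology class, and so they produce line bundles only over an algebraic closure of the ground field. Over a finite field one may hope for more, because F.~K.~Schmidt \cite{Schmidt} showed that there are rational line bundles of every degree. This settles the case $g-d+r\leq 0$. By Serre duality, the case $g-d+r=1$ only asks for a rational effective divisor of degree $g-r-1$. For $r=1$ it was worked out completely by Faber--Grantham--Howe \cite{FGH}, who proved that a curve of genus $g\geq 5$ over a finite field has gonality at most $g$. They ask whether this bound is attained for all $g$ and $q$. We know of no earlier existence theorem that applies to all curves of large genus over a given finite field and allows $g-d+r\geq 2$. Upper bounds for $\#W^r_d(\Fq)$ were given by Khuri-Makdisi \cite{KhuriMakdisi}.

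There are two difficulties. The Lang--Weil estimate requires $q$ to be large compared to $g$. It also requires a geometrically irreducible subvariety defined over $\Fq$, whereas very little is known about the components and singularities of $W^r_d$ for an arbitrary curve, especially when $r\geq 2$. Our main theorem says that rational points nevertheless exist in a range that is linear in the genus.

\begin{theorem}\label{thm:main}
Let $r\geq 1$, put $c_r=2^{-10\cdot 3^r}$, and assume that $q\geq 2^{1/c_r}$. Let $C$ be any curve of genus $g$ over $\Fq$. For every integer $d$ with
\[
g-d+r\leq c_r\,g,
\]
there is a line bundle $L$ of degree $d$ on $C$, defined over $\Fq$, with $h^0(C,L)\geq r+1$.
\end{theorem}

\begin{remark}
The bound on $q$ does not depend on $g$, the characteristic is arbitrary, and $C$ need not have a rational point. We have not optimized the constants. Our method does not reach the geometric constant $1/(r+1)$, and it says nothing about small $q$.
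\end{remark}

The sections of $L$ are constructed one at a time, using a result on arbitrary linear systems. Let $M$ be a line bundle of degree $N$ on $C$, and let $V\subset H^0(C,M)$ be a subspace of dimension $m$. For an effective divisor $F$, let $V(-F)$ be the space of sections in $V$ that vanish on $F$. Define the \emph{rank} and the \emph{defect} of $F$ by
\[
\rk F=m-\dim V(-F),\qquad \df F=\deg F-\rk F.
\]
Divisors of positive defect are those which span a secant plane of unexpectedly small dimension.

\begin{theorem}\label{thm:secant}
Assume that $C$, $M$ and $V$ are defined over $\Fq$, that $m\geq 2$, and that $N\geq 2m-2$. Let $b$ be a positive integer with
\[
2^{16}N^2b\leq m^3\qquad\text{and}\qquad q^b\geq 2^{20(N+g)}.
\]
Then there is an effective divisor $F$, defined over $\Fq$, with $\df F>0$ and $\dim V(-F)\geq b$.
\end{theorem}

\begin{remark}
Some lower bound on $N$ is needed, as the rational normal curve shows. One cannot ask in addition that $\deg F<m$. Indeed, take $C=\mathbb P^1$ and $V=\Fq\cdot 1+f\cdot \Fq[x]_{\leq m-2}$, where $f$ is irreducible of degree at least $m$. Then every rational effective divisor of degree less than $m$ has defect $0$.
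\end{remark}

The proof of Theorem~\ref{thm:secant} is by contradiction. Put $e=m-b$. If there is no such $F$, then one can count exactly the rational pairs consisting of a member of $|V|$ and a subdivisor of any given degree at most $e$. The counts in degrees $e$ and $e-1$ differ by roughly $q^{e-1}$. This difference is also a trace of Frobenius on a piece of the intersection cohomology of the variety of ordered roots
\[
Y=\{(\sigma,x_1,\ldots,x_N)\in |V|\times C^N\mid \dv\sigma=x_1+\dots+x_N\},
\]
namely the piece attached to the irreducible representation of $S_N$ with partition $(N-e,e)$. The following theorem, combined with a bound on Betti numbers, makes the trace too small.

\begin{theorem}\label{thm:vanishing}
Let $\Lambda,u\geq 1$ be integers, and put $k=63\Lambda^2u$. Assume that there is a reduced divisor $D$ of degree $k$ on $C_{\overline{\mathbb F}_q}$ with the following properties.
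\begin{enumerate}
\item[{\rm (a)}] One has $\df(4D)=0$.
\item[{\rm (b)}] Every effective divisor $F$ on $C_{\overline{\mathbb F}_q}$ of degree at most $2k$ satisfies
\[
\deg F\leq \Lambda\,(\rk(2D+F)-2k).
\]
\end{enumerate}
Then the representation $(N-e,e)$ does not occur in $\IH^j(Y)$ for $k\leq e\leq N/2$ and $j<u$.
\end{theorem}

Condition (b) is a weak form of Mumford's linear stability \cite{Mumford}. What matters for us is that its failure is witnessed by a \emph{rational} divisor, by the argument that constructs Harder--Narasimhan filtrations. It does not give much control over the singularities of $Y$. These are handled by a local estimate, Proposition~\ref{prop:weights}, which uses the $\ell$-adic Fourier transform to bound how far the constant sheaf on $Y$ is from being pure.

Varieties of ordered roots and their $S_N$-actions were used to study arithmetic functions on $\Fq[t]$ by Hast--Matei \cite{HastMatei} and by Sawin \cite{SawinIntervals,SawinProgressions}. From Sawin's work we take the plan of playing a vanishing range against an exponential bound for Betti numbers. The linear systems there come from short intervals and arithmetic progressions, where the singularities can be described explicitly. Theorem~\ref{thm:vanishing} may also be viewed as a form of representation stability, whose relation to point counting was developed by Church--Ellenberg--Farb \cite{CEF}.

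The case $r=1$ of Theorem~\ref{thm:main} answers the question of \cite{FGH} negatively for large $g$ and $q$. Here is a consequence of the case $r=2$.

\begin{corollary}
Assume that $q\geq 2^{1/c_2}$ and $g\geq 3/c_2$. If the Jacobian of $C$ is simple over $\Fq$ and the gonality of $C$ over $\Fq$ is at least $g/2$, then $C$ is birational over $\Fq$ to a plane curve of degree less than $(1-c_2)g+3$.
\end{corollary}

\begin{proof}
Take $d=\lceil(1-c_2)g\rceil+2<g$. The theorem gives a map $C\to\mathbb P^2$ of some degree $\nu$ onto a curve of degree $\delta\geq 2$, with $\nu\delta\leq d$. Let $C'$ be the normalization of the image. If $C\to C'$ has separable degree at least $2$, then $C'$ has genus less than $g$, hence genus $0$. The gonality is then at most $\nu<g/2$, which is excluded. So $C'$ is a Frobenius twist of $C$, and twisting back gives the plane model.
\end{proof}

\section{Varieties of roots}

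This section fixes notation and collects the facts on perverse sheaves that we need. Choose a prime $\ell\nmid q$ and an isomorphism $\Ql\cong\mathbb C$. Points, divisors, stalks and cohomology groups are taken over $\overline{\mathbb F}_q$, and ``rational'' means defined over $\Fq$.

Let $X$ be a variety and $E\in\pD^{\geq 0}(X)$. The first three statements below follow from \cite[\S\S 2.2, 4.1, 4.2]{BBD}, and the last one is in \cite[\S 5.3]{BBD}.
\begin{enumerate}
\item[(P1)] If $i: Z\to X$ is a closed immersion, then $Ri^!E$ lies in ordinary degrees $\geq-\dim Z$.
\item[(P2)] If $Z\subset X$ is locally closed and locally defined by $c$ equations, then $E|_Z\in\pD^{\geq-c}$.
\item[(P3)] If the fibres of $f:X\to T$ have dimension at most $\delta$, then $Rf_\ast E\in\pD^{\geq-\delta}$. If $f$ is affine, then $Rf_!E\in\pD^{\geq 0}$.
\item[(P4)] Mixed perverse sheaves have a functorial weight filtration $W$, and the functors $\Gr^W_i$ are exact. A pure perverse sheaf is geometrically semisimple. It decomposes canonically according to the supports of its simple constituents, which we call its \emph{strict supports}.
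\end{enumerate}

Fix $V\subset H^0(C,M)$ over $\Fq$ as in the introduction. We write $n=m-1$ and $P=|V|\cong\mathbb P^n$, and we denote the symmetric powers of $C$ by $C_e$. The rank of a divisor is lower semicontinuous in families. Both rank and defect are monotone under inclusion of divisors.

\begin{definition}
For $I\subset\{1,\ldots,N\}$, let $Y_I\subset P\times C^I$ be the scheme of all $(\sigma,(x_i)_{i\in I})$ with $\sum_{i\in I}x_i\leq\dv\sigma$. We write $Y$ for $Y_{\{1,\ldots,N\}}$, and $\pi_I:Y\to Y_I$ for the projection.
\end{definition}

The map $\pi_I$ is the base change of $C^{N-|I|}\to C_{N-|I|}$ along the residual divisor $\dv\sigma-\sum_{i\in I}x_i$. Thus it is finite and flat, and it is \'etale wherever the residual divisor is reduced.

\begin{lemma}\label{lem:exact}
The functor $\pi_I^\ast$ is perverse $t$-exact, and $\Ql[n]$ is perverse on each $Y_I$.
\end{lemma}

\begin{proof}
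Both $\pi_I$ and $Y_I\to P$ are base changes $T'\to T$ of a finite map $U'\to U$ between smooth varieties of the same dimension $s$. Pullback along a finite map is right $t$-exact. As $T'$ is locally cut out by $s$ equations in $T\times U'$, it is left $t$-exact by (P2).
\end{proof}

Suppose that the general member of $|V|$ is reduced, so that $Y\to P$ is generically an $S_N$-torsor. For $1\leq e\leq N/2$, let $\mathcal L_e$ be the local system on a dense open subset of $P$ given by the representation $(N-e,e)$. It is self-dual and pure of weight $0$. We index intersection cohomology by degrees $0,\ldots,2n$. As $Y\to P$ is finite, $\IH^j(P,\mathcal L_e)$ is the multiplicity space of $(N-e,e)$ in $\IH^j(Y)$.

If $J$ is a set of disjoint pairs in $\{1,\ldots,N\}$, let $\Gamma_J\subset S_N$ be the group generated by the corresponding transpositions. A vector is \emph{anti-invariant} under $\Gamma_J$ if each of these transpositions acts on it by $-1$. For $J=\emptyset$ this is no condition. We use two standard properties of $(N-e,e)$. First, the permutation representation on subsets of size $e$ is the direct sum of $(N-e,e)$ and the permutation representation on subsets of size $e-1$. Second, $(N-e,e)$ is generated by the Specht polynomial $\prod_{i=1}^e(t_{2i-1}-t_{2i})$, so it has nonzero $\Gamma_J$-anti-invariants whenever $|J|\leq e$.

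\section{Weights at multiple roots}

We now study the perverse sheaf $\mathcal K=\Ql[n]$ on $Y$ locally. It has weights at most $n$, and for $a\geq 0$ we put $\mathcal K_a=\Gr^W_{n-a}\mathcal K$. If $\sigma\in P$ has divisor $\sum\mu_xx$, define
\[
H(\sigma)=\sum_{\mu_x\geq 2}\mu_x\,x,\qquad w(\sigma)=\df H(\sigma)+\sum_{\mu_x\geq 2}(\mu_x-2).
\]
The function $w$ does not decrease under specialization. Indeed, the limit of $H(\sigma)$ is contained in the divisor $H$ of the limit. Moreover, if multiple roots of multiplicities $\mu_1,\ldots,\mu_l$ with $l\geq 1$ tend to a root of multiplicity $\mu$, then $\sum(\mu_i-2)\leq\mu-2$.

\begin{proposition}\label{prop:weights}
If the support of $\mathcal K_a$ contains a point lying over $\sigma$, then $a\leq w(\sigma)$.
\end{proposition}

The proof uses the Fourier transform $\FT$ from $X\times V^\vee$ to $X\times V$, relative to a variety $X$. It is a perverse $t$-exact equivalence, it commutes with base change in $X$, and it takes pure objects of weight $i$ to pure objects of weight $i+m$; see \cite[\S 2]{KatzLaumon} and \cite[\S\S 1.2, 1.3]{Laumon}.

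\begin{proof}
We are free to extend $\Fq$. Let $S$ be an irreducible component of the support of $\mathcal K_a$. By the specialization property of $w$, it is enough to treat a general point $y=(\sigma,x_1,\ldots,x_N)$ of $S$. Choose a set $I$ consisting of exactly $\mu_x-1$ of the indices lying over each multiple root $x$, and put $t=|I|$. Then
\begin{equation}\label{eq:w}
w(\sigma)=2t-\rk H(\sigma).
\end{equation}
The map $\pi_I$ is \'etale at $y$. Hence the perverse sheaf $\Ql[n]$ on $Y_I$ has a simple subquotient of weight $n-a$ with support $\pi_I(S)$.

Let $X=C^I$, and let $\mathcal E$ be the vector bundle of rank $t$ on $X$ with fibres $H^0(M|_{\sum_{i\in I}x_i})$. Let $\widehat Y\subset X\times V$ be the zero locus of the evaluation map $X\times V\to\mathcal E$. Away from $X\times\{0\}$, it is a $\mathbb G_m$-torsor over $Y_I$. It follows that ${}^p\mathcal H^0(\overline{\mathbb Q}_{\ell,\widehat Y}[m])$ has a simple subquotient $\mathcal A$ of weight $m-a$ whose support is the cone over $\pi_I(S)$.

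Let $\varphi:\mathcal E^\vee\to X\times V^\vee$ be the transpose of evaluation. Orthogonality of characters gives
\[
\FT(R\varphi_!\Ql[2t])\cong\overline{\mathbb Q}_{\ell,\widehat Y}(-t)[m].
\]
Therefore $\mathcal A(-t)=\FT(\mathcal B)$ for a simple subquotient $\mathcal B$ of ${}^p\mathcal H^{2t}(R\varphi_!\Ql)$, and $\mathcal B$ has weight $2t-a$. By Lemma~\ref{lem:support} below, its support has dimension at most $2t-a$.

We now bound this dimension from below. The pattern of coincidences among the $x_i$ is constant on a dense open subset of $S$, and $I$ contains an index over each multiple root. So on this open set $H(\sigma)=\sum_{i\in I}n_ix_i$ for fixed integers $n_i\geq 0$. Vanishing of the section on this divisor is a closed condition, so it holds on the whole support of $\mathcal A$. Thus, if $x\in X$ is the image of $y$, the complex $\mathcal A|_{\{x\}\times V}$ is supported on the linear subspace $V(-H(\sigma))$. It is nonzero because $y$ is general. Hence $\mathcal B|_{\{x\}\times V^\vee}$ is nonzero, and is a pullback along $V^\vee\to V(-H(\sigma))^\vee$. The fibres of this map have dimension $\rk H(\sigma)$. We conclude that $\rk H(\sigma)\leq 2t-a$, which is the claim by \eqref{eq:w}.
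\end{proof}

\begin{lemma}\label{lem:support}
Let $\varphi:Z\to T$ be a map of quasiprojective varieties over a finite field, with $Z$ smooth. Let $\mathcal B$ be a simple subquotient of a perverse cohomology sheaf of $R\varphi_!\Ql$. Then the weight of $\mathcal B$ is at least the dimension of its support.
\end{lemma}

\begin{proof}
Compactify $\varphi$, and choose an alteration of the compactification that is smooth with strict normal crossings boundary \cite[Theorem 4.1]{deJong}. By the trace map, $R\varphi_!\Ql$ is a direct summand of the analogous complex for the preimage of $Z$. The latter is a successive extension of shifts of complexes $Rh_\ast\Ql$, where $h$ is a proper map from a smooth variety, namely an intersection of boundary components. We may thus assume that $\mathcal B$ is a subquotient of ${}^p\mathcal H^i(Rh_\ast\Ql)$. By purity and the decomposition theorem \cite{Deligne}, \cite[\S 5.4]{BBD}, the sheaf $\mathcal B$ has weight $i$, and $\mathcal B[-i]$ is geometrically a direct summand of $Rh_\ast\Ql$. If the support of $\mathcal B$ has dimension $s$, then $\mathcal B[-i]$ has a nonzero stalk in degree $i-s$. Hence $i-s\geq 0$.
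\end{proof}

The transposition of two equal roots acts trivially on a stalk of $\mathcal K$, but it may act nontrivially on a stalk of $\IC_Y$. The bound on weights shows that in low degrees it cannot happen that many such transpositions all act by $-1$.

\begin{proposition}\label{prop:local}
Assume that the general member of $|V|$ is reduced. Let $y\in Y$ lie over $\sigma$. Let $G$ be a sum of $\kappa$ distinct roots of $\sigma$, each of multiplicity exactly $2$, and assume that $\df(2G)=0$. Let $J$ be the set of the $\kappa$ pairs of indices lying over these roots. Then $\mathcal H^{j-n}(\IC_Y)_y$ has no nonzero $\Gamma_J$-anti-invariants for $j<\kappa-w(\sigma)$.
\end{proposition}

\begin{proof}
Write $w=w(\sigma)$. To an irreducible closed subset $S\subset Y$ attach the set $I(S)$ of indices $i$ such that $x_i$ is a multiple root at the generic point of $S$. Grouping strict supports by this invariant gives a decomposition
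\[
\mathcal K_a=\bigoplus_I\mathcal K_{a,I},
\]
whose summands are permuted by $S_N$. Note that $\mathcal K_{0,\emptyset}=\IC_Y$. Let $J(I)$ be the set of pairs in $J$ that are disjoint from $I$. The group $\Gamma_{J(I)}$ fixes both $y$ and $I$. We prove the following assertion, whose case $a=0$, $I=\emptyset$ is the proposition:
\begin{equation}\label{eq:claim}
\mathcal H^{j-n}(\mathcal K_{a,I})_y\text{ has no nonzero $\Gamma_{J(I)}$-anti-invariants for }j<\kappa-w+a.
\end{equation}
For $a>w$ the stalk vanishes by Proposition~\ref{prop:weights}. We argue by descending induction on $a$, so let $a\leq w$.

Suppose first that $J(I)=\emptyset$, and let $S$ be a strict support of $\mathcal K_{a,I}$ through $y$. Each pair $\{i,i'\}\in J$ has a member, say $i$, in $I$. Then $x_i$ agrees identically on $S$ with another coordinate. Evaluating at $y$ shows that this coordinate is $x_{i'}$. So along $S$, the section vanishes on a divisor $2G'$ where $G'$ has degree $\kappa$ and equals $G$ at $y$. Near $y$ we have $\rk(2G')=2\kappa$, whence $\dim S\leq\kappa+(n-2\kappa)=n-\kappa$. The stalk of $\mathcal K_{a,I}$ at $y$ therefore lies in degrees $\geq\kappa-n$, which gives \eqref{eq:claim}.

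Now suppose that $J(I)\neq\emptyset$. Let $\Delta\subset Y_I$ be the closed subset where every $x_i$, $i\in I$, is a multiple root of the section. Let $\mathcal G$ be the summand of $\Gr^W_{n-a}(\overline{\mathbb Q}_{\ell,Y_I}[n])$ whose strict supports lie in $\Delta$, and put $\mathcal B=\pi_I^\ast\mathcal G$. By Lemma~\ref{lem:exact}, this is a $\Gamma_{J(I)}$-equivariant subquotient of $\mathcal K$. It has weights at most $n-a$, and is supported on $\pi_I^{-1}(\Delta)$. Hence $\Gr^W_{n-a'}\mathcal B$ is an equivariant subquotient of
\[
\bigoplus_{I'\supset I}\mathcal K_{a',I'}.
\]
By (P4) and averaging over the group, it is geometrically an equivariant direct summand. For $a'=a$ this summand contains all of $\mathcal K_{a,I}$. Indeed, if $I(S)=I$, then $\pi_I$ is \'etale at the generic point of $S$, and $\pi_I(S)\subset\Delta$.

The nontrivial group $\Gamma_{J(I)}$ acts trivially on $Y_I$ and fixes $y$. So it acts trivially on $\mathcal B_y$, which thus has no anti-invariants. By the long exact sequence, the anti-invariants in \eqref{eq:claim} inject into those of $\mathcal H^{j+1-n}(W_{n-a-1}\mathcal B)_y$. It remains to see that for $a'>a$, any $\Gamma_{J(I)}$-anti-invariant vector in
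\[
\bigoplus_{I'\supset I}\mathcal H^{j+1-n}(\mathcal K_{a',I'})_y
\]
is zero. Its $I'$-component is anti-invariant under the subgroup $\Gamma_{J(I')}$, which preserves that summand and permutes the others. As $j+1<\kappa-w+a'$, this component vanishes by induction.
\end{proof}

\section{Vanishing of intersection cohomology}

In this section we prove the following more precise form of Theorem~\ref{thm:vanishing}. It implies that theorem because $(N-e,e)$ has nonzero $\Gamma_J$-anti-invariants for $e\geq k$.

\begin{theorem}\label{thm:vanishingtext}
Let $k=63\Lambda^2u$, and let $D=p_1+\dots+p_k$ satisfy {\rm (a)} and {\rm (b)} of Theorem~\ref{thm:vanishing}. Let $J$ be the set of pairs $\{2i-1,2i\}$, $1\leq i\leq k$. Then the general member of $|V|$ is reduced, and $\IH^j(Y)$ has no nonzero $\Gamma_J$-anti-invariants for $j<u$.
\end{theorem}

The idea is that classes of low degree are detected on the locus where most of these pairs sit at the points $p_i$. There, Proposition~\ref{prop:local} applies.

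\begin{proof}
By (b), the system $V$ has no base points. By (a), a general point $p$ has $\rk(2p)=2$. So the nonreduced members form a subset of dimension at most $n-1$.

Let $f:Y\to X=C^{2k}$ record the first $2k$ roots. For $x\in X$ write $F_x=x_1+\dots+x_{2k}$. The fibre $Y_x$ is finite over $|V(-F_x)|$, so it has dimension $n-2k+\df F_x$. We first show that
\begin{equation}\label{eq:bigfibres}
\dim Y^\flat\leq n-u-1,\qquad\text{where } Y^\flat=f^{-1}\{x\mid \df F_x>\Lambda u\}.
\end{equation}
Let $S$ be an irreducible component of $Y^\flat$, and let $T=f(S)$ have dimension $s$. Write $s+\rho$ for the generic value of $\rk F_x$ on $T$, so that $\dim S\leq n-\rho$. Some $s$ of the coordinates define a surjection $T\to C^s$. So there is a point $x'\in T$ with $F_{x'}=D'+F$, where $D'\leq 2D$ has degree $s$. Then
\[
\rk(2D+F)\leq\rk F_{x'}+(2k-s)\leq 2k+\rho,
\]
and (b) gives $2k-s=\deg F\leq\Lambda\rho$. In particular $\rho\geq 0$. The generic defect on $T$ is $2k-s-\rho$, which is thus at most $\Lambda\rho$. It exceeds $\Lambda u$, so $\rho>u$, proving \eqref{eq:bigfibres}.

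Put $\mathcal I=\IC_Y[-n]\in\pD^{\geq n}$ and $\mathcal R=Rf_\ast\mathcal I$. Let $\mathcal R'$ be the direct image on $X$ of $\mathcal I|_{Y\setminus Y^\flat}$. By \eqref{eq:bigfibres} and (P1), the cone of $\mathcal R\to\mathcal R'$ lies in ordinary degrees $\geq u$. Hence $\mathcal R$ and $\mathcal R'$ have the same cohomology in degrees $j<u$, on $X$ and on every closed subset of $X$. By (P3), we have $\mathcal R'\in\pD^{\geq 2k-\Lambda u}$.

Call a coordinate $x_{2i-1}$ or $x_{2i}$ of $x\in X$ \emph{pinned} if it equals $p_i$. Let $Z\subset X$ be the closed, $\Gamma_J$-stable subset where all but at most $2\Lambda u$ coordinates are pinned. Stratify $X\setminus Z$ by the set of pinned coordinates. Each stratum $\Sigma$ is a product of $s>2\Lambda u$ affine curves, and is locally defined by $2k-s$ equations. So $\mathcal R'|_\Sigma\in\pD^{\geq s-\Lambda u}$ by (P2), and $H^j_c(\Sigma,\mathcal R')=0$ for $j<u$ by (P3). It follows that the restriction map
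\[
\IH^j(Y)=H^j(X,\mathcal R)\to H^j(Z,\mathcal R)
\]
is injective for $j<u$.

Push $\mathcal R|_Z$ forward to $Z/\Gamma_J$ and take the anti-invariant summand. It suffices to show that its stalks vanish in degrees $j<u$. Fix $x\in Z$, and let $J_0\subset J$ consist of the pairs both of whose coordinates are pinned. The group $\Gamma_{J_0}$ fixes $x$ and acts trivially on $Y_x$. By proper base change, we are reduced to showing that $H^j(Y_x,\mathcal I)$ has no nonzero $\Gamma_{J_0}$-anti-invariants for $j<u$.

Let $k_0=|J_0|\geq k-2\Lambda u$, and let $D_0\leq D$ be the sum of the corresponding points. Every point of $Y_x$ lies over some $\sigma\in|V(-2D_0)|$. For such a section put
\[
z(\sigma)=\deg H(\sigma)-2k_0.
\]
Let $v=5\Lambda^2u$, and let $B\subset Y_x$ be the closure of the locus where $z(\sigma)>4v$. By Lemma~\ref{lem:multipleroots} below,
\[
\dim B\leq n-2k_0-5\Lambda u\leq n-2k-u.
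\]
As $\mathcal I|_{Y_x}\in\pD^{\geq n-2k}$ by (P2), it follows from (P1) that $H^j(Y_x,\mathcal I)$ injects into $H^j(Y_x\setminus B,\mathcal I)$ for $j<u$.

Finally, take a point of $Y_x\setminus B$ over $\sigma$, and write $z=z(\sigma)\leq 4v$. At least $k_0-z$ points of $D_0$ are roots of multiplicity exactly $2$. The divisor $H(\sigma)$ is the sum of $2D_0$, which has defect $0$, and an effective divisor of degree $z$. So each of the two terms of $w(\sigma)$ is at most $z$. Since
\[
k_0-3z\geq 63\Lambda^2u-2\Lambda u-60\Lambda^2u\geq u,
\]
Proposition~\ref{prop:local} shows that the stalk of $\mathcal I$ at this point has no $\Gamma_{J_0}$-anti-invariants in degrees $j<u$. The same then holds for $H^j(Y_x\setminus B,\mathcal I)$, and the proof is complete.
\end{proof}

We still owe the bound on sections with many multiple roots.

\begin{lemma}\label{lem:multipleroots}
For $1\leq v\leq k$, the set of $\sigma\in|V(-2D_0)|$ with $z(\sigma)>4v$ has dimension at most $n-2k_0-v/\Lambda$.
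\end{lemma}

\begin{proof}
Write $\dv\sigma=2D_0+R$. If the part of $R$ supported on $D_0$ has degree less than $v$, then the multiple roots away from $D_0$ have total multiplicity more than $3v$. Also $\lfloor\mu/2\rfloor\geq\mu/3$ for $\mu\geq 2$. So $R$ contains either a divisor $F$ of degree $v$ supported on $D_0$, or a divisor $F=2G$ with $\deg G=v$. In both cases, monotonicity of the defect gives
\[
\rk(2D_0+F)-2k_0\geq\rk(2D+F)-2k.
\]
In the first case there are finitely many choices of $F$, and (b) gives the bound.

For the second case, take an irreducible component of the variety of pairs $(\sigma,G)\in P\times C^v$ with $2D_0+2G\leq\dv\sigma$. Let $T\subset C^v$ be its image, let $s=\dim T$, and let $\rho$ be the generic value of $\rk(2D+2G)-2k$ on $T$. Then $\rho\geq 2v/\Lambda$ by (b). Moreover, $T$ contains a point having $p_1,\ldots,p_s$ among its coordinates, so $\rho\geq 2s$ by (a). The dimension of the component is therefore at most
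\[
s+n-2k_0-\rho\leq n-2k_0-\rho/2\leq n-2k_0-v/\Lambda.\qedhere
\]
\end{proof}

\section{Betti numbers}

To keep $q$ independent of $g$, we need a bound on Betti numbers that is only exponential in $N+g$. The argument combines two ideas of Katz: induction on hyperplane sections \cite{KatzBetti}, and semicontinuity for the lowest cohomology sheaf of a perverse sheaf \cite{KatzSemicontinuity}. Bounds of a similar nature, in terms of polar multiplicities, appear in \cite{SawinProgressions}. Throughout this section we work over $\overline{\mathbb F}_q$.

\begin{proposition}\label{prop:betti}
Assume that the general member of $|V|$ is reduced. For $1\leq e\leq N/2$,
\[
\sum_j\dim\IH^j(P,\mathcal L_e)\leq 2^{18(N+g)}.
\]
\end{proposition}

For a complex $E$ on a projective space, let $\chi_i(E)$ be the Euler characteristic of its restriction to a general $i$-plane, with $\chi_i=0$ for $i<0$. We use the additive invariants
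\[
\gamma_i(E)=(-1)^i\bigl(\chi_i(E)-2\chi_{i-1}(E)+\chi_{i-2}(E)\bigr).
\]

\begin{proof}
Twist $M$ by a general effective divisor of degree $2g$ to get a line bundle $\widetilde M$. Then $P$ is a linear subspace of $\widetilde P=|\widetilde M|$, which has dimension $\nu=N+g$. Let $\widetilde Y\subset\widetilde P\times C_e$ be the variety of pairs $(\sigma,F)$ with $F\leq\dv\sigma$. It is a projective bundle over $C_e$, and is finite over $\widetilde P$. If $\mathcal F$ denotes the direct image of $\Ql$ on $\widetilde P$, then $\mathcal F[\nu]$ is perverse. As $\mathcal F$ is a sheaf, (P2) shows that $\mathcal F|_P[n]$ is perverse as well.

On a dense open subset of $P$, the sheaf $\mathcal F$ contains $\mathcal L_e$ as a direct summand. So $\IC(\mathcal L_e)$ is a subquotient of $\mathcal F|_P[n]$. Put $E=\IC(\mathcal L_e)[-n]$. For $i\leq n$, Lemmas~\ref{lem:polar} and~\ref{lem:euler} below give
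\[
0\leq\gamma_i(E)\leq\gamma_i(\mathcal F|_P)\leq\gamma_i(\mathcal F)\leq 2^{11\nu+8}.
\]
Summing twice, we get $|\chi_i(E)|\leq(i+1)^2\,2^{11\nu+8}\leq 4^i\,2^{11\nu+8}$.

Let $\beta_i$ be the sum of the Betti numbers of $E$ on a general $i$-plane. The restriction of $E[i]$ to this plane is perverse and self-dual, by generic base change. By (P3), the cohomology of $E$ on the plane injects, in degrees less than $i$, into that of a hyperplane section. By duality, the degrees different from $i$ contribute at most $2\beta_{i-1}$. Hence $\beta_i\leq|\chi_i(E)|+4\beta_{i-1}$. As $n\leq\nu$ and $\nu\geq 2$, we obtain
\[
\beta_n\leq(n+1)\,4^n\,2^{11\nu+8}\leq 2^{14\nu+8}\leq 2^{18\nu}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:polar}
Let $E$ be a complex on $\mathbb P^a$ such that $E[a]$ is perverse. Then $\gamma_i(E)\geq 0$ for $0\leq i\leq a$. If $P'\subset\mathbb P^a$ is a linear subspace such that $E|_{P'}[\dim P']$ is perverse, then $\gamma_i(E|_{P'})\leq\gamma_i(E)$ for $0\leq i\leq\dim P'$.
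\end{lemma}

\begin{proof}
Let $\Phi$ be the smooth irreducible variety of linear embeddings $\phi:\mathbb P^i\to\mathbb P^a$. Let $t_1$ be the first coordinate on $\mathbb A^i\subset\mathbb P^i$, with $t_1=0$ if $i=0$, and let $\mathcal L_\psi$ be a nontrivial Artin--Schreier sheaf. Direct image with compact supports along $\mathbb A^i\times\Phi\to\Phi$ gives a complex $R$ with stalks
\[
R_\phi=R\Gamma_c(\mathbb A^i,\phi^\ast E\otimes\mathcal L_\psi(t_1)).
\]
The evaluation map $\mathbb A^i\times\Phi\to\mathbb P^a$ is smooth, so $R\in\pD^{\geq i+\dim\Phi}$ by (P3). By (P1), the sheaf $\mathcal H^i(R)$ has no local sections supported on a proper closed subset. As $\Phi$ is normal, the dimension of any stalk of $\mathcal H^i(R)$ is at most its generic rank.

We claim that this generic rank is $\gamma_i(E)$. This is clear for $i=0$, so let $i\geq 1$, and let $\phi$ be general. Then $\phi^\ast E[i]$ is perverse on $\mathbb A^i$, and so is its Fourier transform. Up to shift, $R_\phi$ is a general stalk of this transform, so it is concentrated in degree $i$. The function $t_1$ comes from a pencil of hyperplanes, whose member at infinity is general. Hence $Rt_{1!}\phi^\ast E$ is unramified at infinity, with generic virtual rank $\chi_{i-1}-\chi_{i-2}$. The Grothendieck--Ogg--Shafarevich formula now shows that $R_\phi$ has Euler characteristic
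\[
(\chi_i-\chi_{i-1})-(\chi_{i-1}-\chi_{i-2}),
\]
which proves the claim. Applied to $P'$, the claim identifies $\gamma_i(E|_{P'})$ with the dimension of the stalk of $\mathcal H^i(R)$ at a general embedding into $P'$. Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:euler}
In the notation of the proof of Proposition~\ref{prop:betti}, one has $|\chi_i(\mathcal F)|\leq 2^{11\nu+6}$ for $i\leq\nu$.
\end{lemma}

\begin{proof}
Let $W\subset H^0(\widetilde M)$ be a general subspace of dimension $i+1$. Let $\mathcal E$ be the bundle on $C_e$ with fibres $H^0(\widetilde M|_F)$. Then $\chi_i(\mathcal F)$ is the Euler characteristic of the zero scheme of the evaluation section of $\mathcal E(1)=\mathcal E\boxtimes\mathcal O(1)$ on $C_e\times|W|$.

This section is transverse to the zero section. Indeed, at a zero $(F,\sigma)$, the cokernel of its derivative is the cokernel of $W\to H^0(\widetilde M|_G)$, where $G$ is the greatest common divisor of $F$ and $\dv\sigma-F$. Fix $j=\deg G$, with $1\leq j\leq e$. As $\widetilde M(-2G)$ is nonspecial, the pairs $(G,\sigma)\in C_j\times\widetilde P$ with $2G\leq\dv\sigma$ form a family of dimension $\nu-j$. Containing $\sigma$ imposes $\nu-i$ conditions on $W$. The failure of $W/\sigma\to H^0(\widetilde M|_G)$ to be surjective imposes $\max(0,i-j+1)$ more. The total exceeds $\nu-j$, so a general $W$ is as claimed.

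Writing $h$ for the hyperplane class of $|W|$, we get
\[
\chi_i(\mathcal F)=\int_{C_e\times|W|}c_e(\mathcal E(1))\,c(\mathcal E(1))^{-1}\,c(T_{C_e})\,(1+h)^{i+1}.
\]
This number does not change if we lift $(C,\widetilde M)$ to characteristic $0$. Let $x$ be the class of $C_{e-1}\subset C_e$, and let $\theta$ be the pullback of the theta class. The formulas in \cite[Chapters VII and VIII]{ACGH} give
\begin{gather*}
c(T_{C_e})=(1+x)^{e-g+1}\exp\Bigl(\frac{-\theta}{1+x}\Bigr),\qquad\int_{C_e}x^{e-l}\frac{\theta^l}{l!}=\binom gl,\\
c(\mathcal E(1))=(1+h)^{\nu+1}(1+h-x)^{e-\nu-1}\exp\Bigl(\frac{\theta}{1+h-x}\Bigr).
\end{gather*}
As a power series in $x,h,\theta$, the integrand is thus dominated coefficientwise by
\[
(1-x-h)^{-\alpha}\exp\Bigl(\frac{3\theta}{1-x-h}\Bigr),\qquad\alpha=6(\nu+1).
\]
Evaluating at $x=h=1/4$ shows that the coefficient of $x^{e-l}h^i$ in $(1-x-h)^{-\alpha-l}$ is at most $4^{e+i}2^{\alpha+l}$. Therefore
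\[
|\chi_i(\mathcal F)|\leq\sum_l\binom gl3^l\,4^{e+i}\,2^{\alpha+l}=7^g\,4^{e+i}\,2^\alpha\leq 2^{11\nu+6}.\qedhere
\]
\end{proof}

\section{Special divisors over finite fields}

We now turn to the arithmetic statements, beginning with secant planes. Let $A_d$ denote the number of rational effective divisors of degree $d$ on $C$. The zeta function is
\[
\sum_dA_dT^d=\exp\Bigl(\sum_{d\geq 1}\#C(\mathbb F_{q^d})\frac{T^d}d\Bigr)=\frac{\prod_{i=1}^{2g}(1-\alpha_iT)}{(1-T)(1-qT)},\qquad|\alpha_i|=q^{1/2}.
\]
From this we read off, for $d\geq 1$, that
\begin{equation}\label{eq:weil}
A_d\geq\frac{q^d+1-2gq^{d/2}}{d},\qquad|A_d-qA_{d-1}|\leq 4^gq^{d/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:secant}]
Suppose that every rational effective divisor $F$ with $\dim V(-F)\geq b$ has defect $0$. This applies in particular to all rational effective divisors of degree at most $e=m-b$. As $N\geq m$, the hypotheses give $m\geq 2^{16}b$. They also give $e\leq m-1\leq N/2$.

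We first check that Theorem~\ref{thm:vanishingtext} applies, with
\[
\Lambda=\lceil 4N/m\rceil\leq 5N/m,\qquad u=4b,\qquad k=63\Lambda^2u\leq 6300\,N^2b/m^2<m/10.
\]
Since $q^{k/2}\geq 2^{20(N+g)}$, Weil's bound shows that $C$ has a closed point $D$ of degree $k$. Condition (a) holds because $4D$ is rational of degree at most $e$. For (b), consider the linear system $V'=V(-2D)\subset H^0(M(-2D))$, which has dimension $m'=m-2k>4m/5$. The rank of a divisor $F$ with respect to $V'$ is $\rk(2D+F)-2k$, and $V'(-F)\neq 0$ if $\deg F\leq 2k$. If (b) failed, then Lemma~\ref{lem:HN} below would give a rational effective $F$ with $\df(2D+F)>0$ and $\dim V(-2D-F)>m'/2\geq b$. This contradicts our assumption.

Thus the general member of $|V|$ is reduced, and $\IH^j(P,\mathcal L_e)=0$ for $j<4b$. By Poincar\'e duality, the same holds for $j>2n-4b$. The group $\IH^j(P,\mathcal L_e)$ is pure of weight $j$. Proposition~\ref{prop:betti} therefore gives
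\begin{equation}\label{eq:upper}
|\tau|\leq 2^{18(N+g)}q^{n-2b},\qquad\text{where }\tau=\sum_j(-1)^j\,\mathrm{Tr}\bigl(\mathrm{Frob}_q,\IH^j(P,\mathcal L_e)\bigr).
\end{equation}

We now compute $\tau$. For $d\in\{e-1,e\}$, let $Y^{(d)}\subset P\times C_d$ be the variety of pairs $(\sigma,F)$ with $F\leq\dv\sigma$. It is finite and flat over $P$, and generically it is the cover whose fibres are the sets of $d$ roots. Hence
\[
\IH^j(Y^{(e)})\cong\IH^j(Y^{(e-1)})\oplus\IH^j(P,\mathcal L_e),
\]
compatibly with Frobenius. Over the open subset of $C_d$ where the defect is $0$, the variety $Y^{(d)}$ is a $\mathbb P^{m-d-1}$-bundle. By assumption this open subset contains all rational points of $C_d$. So $Y^{(d)}$ is smooth at each of its rational points, and the trace formula gives
\[
\sum_j(-1)^j\,\mathrm{Tr}\bigl(\mathrm{Frob}_q,\IH^j(Y^{(d)})\bigr)=\#Y^{(d)}(\Fq)=A_d\,\frac{q^{m-d}-1}{q-1}.
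\]
Subtracting, we find
\[
\tau=A_e\frac{q^b-1}{q-1}-A_{e-1}\frac{q^{b+1}-1}{q-1}=-A_{e-1}+(A_e-qA_{e-1})\frac{q^b-1}{q-1}.
\]
By \eqref{eq:weil}, the last term has absolute value at most $4^gq^{e/2+b}$. This is at most $4^gq^{n-2b}$, as $m\geq 5b+2$. On the other hand $e-1=n-b$ and $q^{(e-1)/2}\geq q^b\geq 4g$, so \eqref{eq:weil} gives $A_{e-1}\geq q^{n-b}/2m$. Comparing with \eqref{eq:upper} yields
\[
q^b\leq 2m\bigl(2^{18(N+g)}+4^g\bigr)\leq 4N\cdot 2^{18(N+g)}<2^{20(N+g)},
\]
contrary to the hypothesis on $q$.
\end{proof}

The next lemma supplied the rational destabilizing divisor.

\begin{lemma}\label{lem:HN}
Let $V'$ be a linear system on $C$ over $\Fq$, of dimension $m'$ and degree at most $N$, and let $\Lambda\geq 2N/m'$. Suppose that some effective divisor $F$ over $\overline{\mathbb F}_q$ satisfies $V'(-F)\neq 0$ and $\deg F>\Lambda\rk_{V'}F$. Then there is a rational effective divisor $F$ with $\deg F>\Lambda\rk_{V'}F$ and $\dim V'(-F)>m'/2$.
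\end{lemma}

\begin{proof}
For a nonzero subspace $W\subset V'\otimes\overline{\mathbb F}_q$ with base divisor $B(W)$, put
\[
\phi(W)=\deg B(W)-\Lambda\,\mathrm{codim}\,W.
\]
By assumption the maximum of $\phi$ is positive. A subspace where it is attained has codimension less than $N/\Lambda\leq m'/2$. So any two such subspaces $W_1,W_2$ have nonzero intersection. Now $B(W_1+W_2)$ is the greatest common divisor of $B(W_1)$ and $B(W_2)$, while $B(W_1\cap W_2)$ contains their least common multiple. Thus
\[
\phi(W_1\cap W_2)+\phi(W_1+W_2)\geq\phi(W_1)+\phi(W_2),
\]
and the maximum is also attained at $W_1\cap W_2$. Consequently there is a smallest subspace $W$ where it is attained. This subspace is Galois stable, and $F=B(W)$ has the required properties.
\end{proof}

It remains to iterate Theorem~\ref{thm:secant}, starting from the canonical system.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
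Write $c=c_r$. If $cg<1$, then $d\geq g+r$. In that case any rational line bundle of degree $d$ will do, and one exists by Schmidt's theorem. So assume that $cg\geq 1$. Put
\[
\epsilon_i=2^{-10(3^i-1)},\qquad\text{so that}\qquad\epsilon_0=1,\quad\epsilon_{i+1}=2^{-20}\epsilon_i^3,\quad\epsilon_r=2^{10}c.
\]
For $0\leq i\leq r$ we construct a rational line bundle $M_i$ with
\[
h^0(M_i)\geq\epsilon_i\,g,\qquad h^1(M_i)\geq i+1.
\]
Take $M_0=\omega_C$. Given $M_i$ with $i<r$, let $V=H^0(M_i)$, of dimension $m$, and let $N=\deg M_i$. As $M_i$ is special and $m\geq 2$, Clifford's theorem gives $2m-2\leq N\leq 2g-2$. Let $b=\lceil\epsilon_{i+1}g\rceil\leq 2\epsilon_{i+1}g$. Then
\[
2^{16}N^2b\leq 2^{16}\cdot 4g^2\cdot 2^{-19}\epsilon_i^3g\leq m^3,\qquad q^b\geq 2^{\epsilon_rg/c}=2^{1024g}\geq 2^{20(N+g)}.
\]
Let $F$ be the divisor given by Theorem~\ref{thm:secant}, and put $M_{i+1}=M_i(-F)$. Then $h^0(M_{i+1})\geq b$, and Riemann--Roch gives
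\[
h^1(M_{i+1})=h^1(M_i)+\df F\geq i+2.
\]

The line bundle $L_0=\omega_C\otimes M_r^{-1}$ now satisfies $h^0(L_0)\geq r+1$ and $h^1(L_0)\geq 2^{10}cg$. We adjust its degree to be $d$. Let $s=\lceil cg\rceil\leq 2cg$. As $q^{s/2}\geq 2^{g/2}\geq 2g$, the bound \eqref{eq:weil} shows that there are rational effective divisors of every degree at least $s$. If $\deg L_0\leq d-s$, we add one of degree $d-\deg L_0$, and are done. Otherwise we subtract one of degree $\deg L_0-d+2s$. This gives a line bundle $L_1$ of degree $d-2s$ with $h^1(L_1)\geq 2^{10}cg$, so that
\[
h^0(L_1)=d-2s-g+1+h^1(L_1)\geq r+1-5cg+2^{10}cg\geq r+1.
\]
Adding a rational effective divisor of degree $2s$ to $L_1$ produces the required line bundle $L$.
\end{proof}

\end{document}
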